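# Spherical maximal functions over Cantor sets of radii at the critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spherical maximal operator with radii in the middle-third Cantor set is bounded on $L^p(\mathbb R^d)$ at the critical exponent $p=1+\frac{\log_32}{d-1}$, for every $d\ge2$, and that its global version is of weak type $(p,p)$. This solves a problem of Roos and Seeger. In contrast, for the middle-half Cantor set in the plane even the weak type estimate fails. More generally, the conjectured characterization of $L^p$ boundedness by covering numbers is false for $d=2$ and $4/3<p\le2$.

## 1. Introduction

Let $d\ge2$ and let $\sigma_t$ be normalized surface measure on the sphere of radius $t$ in $\mathbb R^d$. For $E\subset(0,\infty)$ put
$$A_tf=f*\sigma_t,\qquad M_Ef=\sup_{t\in E}|A_tf|.$$
Estimates for $M_E$ are understood a priori, for $f\in C_c(\mathbb R^d)$. Let $\mathcal N(E,\delta)$ be the least number of intervals of length $\delta$ that cover $E$.

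### Previous results

The full maximal operator is bounded on $L^p$ exactly when $p>d/(d-1)$, by Stein [St] and Bourgain [B2]. Let $E\subset[1,2]$ have upper Minkowski dimension $\beta$. Seeger, Wainger and Wright [SWW1] proved that $M_E$ is bounded for $p>1+\beta/(d-1)$ and unbounded below this exponent. Testing on small balls gives the necessary condition
$$\sup_{0<\delta<1}\delta^{(d-1)(p-1)}\mathcal N(E,\delta)<\infty.\tag{1.1}$$
For $1<p<d/(d-1)$, the following is known about its sufficiency; see [RS, §3].

- It is sufficient for radial functions [SWW2].
- It implies restricted weak type, by the argument of Bourgain [B1].
- Strong type holds if $\sum_j\big(2^{-j(d-1)(p-1)}\mathcal N(E,2^{-j})\big)^{1/(p-1)}<\infty$ [SWW1]. This excludes self-similar Cantor sets at their critical exponent.
- Seeger, Tao and Wright [STW] proved endpoint estimates under a regularity hypothesis, which holds for convex sequences such as $\{1+n^{-a}\}$.

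Roos and Seeger conjecture that (1.1) is always sufficient in this range [RS, Problem 3.2]. They make a logarithmic version of the conjecture for $p=d/(d-1)$ [RS, Problem 3.4]. In the plane it says that $\sup_\delta\delta\log(1/\delta)\mathcal N(E,\delta)<\infty$ implies $L^2$ boundedness.

As a model problem they ask whether, for the middle-third Cantor set, $M_E$ is of weak or even strong type at the critical exponent, and whether its global version is of weak type [RS, Problem 3.3]. The sufficiency of (1.1) is again recorded as open in the recent paper [FLLRS].

### New results

For an integer $B\ge3$ let
$$E_B=\Big\{1+\sum_{i\ge1}e_ih_i:\ e_i\in\{0,1\}\Big\},\qquad h_i=(B-1)B^{-i}.$$
Thus $E_3$ and $E_4$ are the middle-third and middle-half Cantor sets in $[1,2]$.

**Theorem 1.** *Let $d\ge2$, let $B\ge3$ be odd, and let $p=1+\frac{\log_B2}{d-1}$.*

1. *$M_{E_B}$ is bounded on $L^p(\mathbb R^d)$.*
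2. *If $\mathcal E=\bigcup_{k\in\mathbb Z}2^kE_B$, then $M_{\mathcal E}$ is of weak type $(p,p)$.*

The case $B=3$ answers every part of [RS, Problem 3.3]. Testing on the indicator of the unit ball shows that the second statement cannot be improved to strong type.

**Theorem 2.** *Let $d=2$ and $4/3<p\le2$. There is a compact set $E\subset[1,2]$ such that $M_E$ is not of weak type $(p,p)$, although for $0<\delta<1/2$*
$$\mathcal N(E,\delta)\approx\delta^{1-p}\quad(p<2),\qquad \mathcal N(E,\delta)\approx\frac1{\delta\log(1/\delta)}\quad(p=2).$$
*For $p=3/2$ one can take $E=E_4$.*

So the conjectures in [RS, Problems 3.2 and 3.4] are false in the plane, in both their local and global forms. Taking $p=1+\log_32$, the two theorems give sets with comparable covering numbers at all scales and opposite endpoint behavior. We do not decide the conjectures for arbitrary sets when $d\ge3$, or when $d=2$ and $p\le4/3$.

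### Method

We follow the endpoint scheme that Basak, Choudhary, Shen and Spector use for power weights [BCSS, Lemma 2.10 and §5]. They conjugate their operator by powers of the scale, so that a whole segment of exponents becomes critical for one fixed measure. They prove restricted estimates along this segment and recover strong type by real interpolation. We do the same with the measure $\nu$ of Section 3.

In [BCSS] the restricted estimate comes from summing a geometric series. Here different scales can accumulate at the same point, and Lemma 3 supplies the missing estimate. Its proof combines an entropy increment argument, Welch's moment inequality [W], and the high-order vanishing of $\prod_k(1+z^{B^k})$ at $z=-1$ for odd $B$. Zeros of this kind are familiar, as an obstacle, from the Favard length problem [BLV]. The passage from frequency pieces to $L^p$ is in the spirit of [PRS].

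For $B=4$ the Cantor set tiles an interval. We show that the tiling survives a small curvature, which gives Theorem 2.

## 2. A one-dimensional lemma

In Sections 2–4, $B$ is odd, $E=E_B$, $p$ is as in Theorem 1, and $\delta_j=B^{-j}$. Write $e_i(t)$ for the digits of $t\in E$. For a word $v\in\{0,1\}^j$ put
$$|v|=j,\qquad t_v=1+\sum_{i\le j}v_ih_i,\qquad I_v=[t_v,t_v+\delta_j].$$
The $2^j$ intervals $I_v$ are disjoint and cover $E$. The first $k$ letters of $v$ are denoted by $v|k$.

Given a measurable map $t:\mathbb R\to E$ and a measurable set $V\subset\mathbb R$, define
$$\mathcal C_j(V)=\delta_j^{-1}\sum_L\sum_{|v|=j}\big|\{s\in V\cap L:\ t(s)\in I_v\}\big|^2,$$
where $L$ runs over the intervals $[k\delta_j,(k+1)\delta_j)$, $k\in\mathbb Z$. Clearly $\mathcal C_j(V)\le|V|$.

**Lemma 3.** *Let $N\ge1$ and $m>2N^2$ be integers. For each $a$ in a finite index set, suppose we are given an integer $j(a)\ge m$, a $C^1$ function $\phi_a$ on $[1,2]$ with $|\phi_a'-1|\le B^{-2m}$, and a measurable set*
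$$X_a\subset\{s:\ |s-\phi_a(t(s))|\le2\delta_{j(a)}\}.$$
*Put $V_j=\bigcup_{j(a)=j}X_a$, $V=\bigcup_jV_j$, $S_a=2^{j(a)}\delta_{j(a)}$ and $S=\sum_aS_a$. Then*
$$\sum_j\mathcal C_j(V_j)\lesssim m^3|V|+m^{-N}S,$$
*with a constant depending only on $B$ and $N$.*

**Proof.** Throughout, $j\ge m$. If $|v|=j(a)$, then $\{s\in X_a:t(s)\in I_v\}$ lies in an interval of length $6\delta_{j(a)}$. Let $V_j^*$ be the union of the intervals $L$ of length $\delta_j$ that meet $V_j$. Then
$$\sum_j|V_j^*|\le8S.\tag{2.1}$$

Partition $V$ into measurable sets $Z_a\subset X_a$ by assigning each $s$ to an index $a$ with $s\in X_a$ and $j(a)$ maximal. The sets
$$W_j=\bigcup_{j(a)\ge j+m}Z_a$$
decrease with $j$. A point of $Z_a$ belongs to $V_j\setminus W_j$ only if $j(a)-m<j\le j(a)$. Therefore
$$\sum_j\mathcal C_j(V_j)\le2m|V|+2\sum_j\mathcal C_j(V_j\cap W_j).\tag{2.2}$$

**Step 1. At most scales the digits are almost independent.** Put
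$$\mu_a(v)=|\{s\in Z_a:t(s)\in I_v\}|,\qquad H_a(k)=\sum_{|v|=k}\mu_a(v)\log\big(2^k\mu_a(v)\big).$$
The inequality $x\log(x/y)\ge(\sqrt x-\sqrt y)^2+x-y$ gives, for $k\le k'$,
$$H_a(k')-H_a(k)\ge\sum_{|v|=k'}\Big(\sqrt{\mu_a(v)}-\sqrt{2^{k-k'}\mu_a(v|k)}\Big)^2.\tag{2.3}$$
In particular $H_a$ is nondecreasing. Since $\mu_a(v)\le6\delta_{j(a)}$ when $|v|=j(a)$,
$$H_a(j(a))-H_a(0)\le|Z_a|\log\frac{6S_a}{|Z_a|}\le(N+2)|Z_a|\log m+6m^{-N-2}S_a.$$
Here we used $\log x\le\log y+x/y$ with $y=m^{N+2}$. Define
$$\eta_j=\sum_{j(a)\ge j+m}\big(H_a(j+m)-H_a(j-m)\big).$$
Each increment of $H_a$ occurs for at most $2m$ values of $j$. Hence
$$\sum_j\eta_j\lesssim m^2|V|+m^{-N-1}S.\tag{2.4}$$

**Step 2. At most scales the density of $W_j$ is almost translation invariant.** Let $\zeta_j(s)=(2\delta_j)^{-1}e^{-|s|/\delta_j}$, so that $\widehat\zeta_j(\xi)=(1+\delta_j^2\xi^2)^{-1}$. Put
$$\kappa_j=\|\zeta_j*1_{W_j}\|_2^2-\|\zeta_{j-m}*1_{W_j}\|_2^2\ge0.$$
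Shifting the index in the second term gives
$$\sum_j\kappa_j\le\sum_j\big(\|\zeta_j*1_{W_j}\|_2^2-\|\zeta_j*1_{W_{j+m}}\|_2^2\big)\le2\sum_j|W_j\setminus W_{j+m}|\le2m|V|.\tag{2.5}$$

Let $\tau_iF=F(\cdot-h_i)$. If $i>j-m$, then $h_i\le\delta_{j-m}$. With $u=\delta_{j-m}^2\xi^2$ we thus have
$$|1-e^{-\mathrm ih_i\xi}|^2\lesssim\frac u{1+u}\lesssim1-\frac{\widehat\zeta_{j-m}(\xi)^2}{\widehat\zeta_j(\xi)^2}.$$
By Plancherel's theorem,
$$\|(1-\tau_i)(\zeta_j*1_{W_j})\|_2^2\lesssim\kappa_j\qquad(i>j-m).\tag{2.6}$$

**Step 3. Changing a few digits acts as a translation.** Fix $j$. Write $F\equiv G$ if $F-G=F_1+F_2$ with $\|F_1\|_\infty\lesssim B^{-m}$ and $\|F_2\|_2^2\lesssim\eta_j$.

Let $J^*$ be a set of integers in $(j-m,j]$. For $e\in\{0,1\}^{J^*}$ define
$$g_e=\zeta_j*1_{\{s\in W_j:\ e_i(t(s))=e_i\text{ for all }i\in J^*\}}.$$
Then $0\le g_e\le1$. We claim that
$$g_e\equiv\Big(\prod_{i\in J^*}\tau_i^{e_i}\Big)g_0.\tag{2.7}$$

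In this step, sums run over indices $a$ with $j(a)\ge j+m$ and over words $v$ of length $j+m$ that vanish on $J^*$. Let $v+e$ be the word obtained by writing $e$ in the positions $J^*$. Put $h=\sum_{i\in J^*}e_ih_i\le\delta_{j-m}$ and
$$G_e=\sum_{a,v}\mu_a(v+e)\,\zeta_j(\cdot-\phi_a(t_v)).$$
Suppose $s\in Z_a$ and $t(s)\in I_{v+e}$. Then $|s-\phi_a(t_v+h)|\le4\delta_{j+m}$, and the bound on $\phi_a'-1$ gives $|s-h-\phi_a(t_v)|\le5\delta_{j+m}$. Since $\log\zeta_j$ is $\delta_j^{-1}$-Lipschitz,
$$g_e(\cdot+h)=\exp(O(B^{-m}))\,G_e.$$
Thus $G_e\lesssim1$ and $|g_e(\cdot+h)-G_e|\lesssim B^{-m}$. By Cauchy–Schwarz,
$$|G_e-G_0|^2\le2(G_e+G_0)\sum_{a,v}\Big(\sqrt{\mu_a(v+e)}-\sqrt{\mu_a(v)}\Big)^2\zeta_j(\cdot-\phi_a(t_v)).$$
The words $v$ and $v+e$ have the same first $j-m$ letters. Integrating and using (2.3), we get $\|G_e-G_0\|_2^2\lesssim\eta_j$. This proves (2.7).

**Step 4. The digits are locally unbiased.** Put $b=2N^2$ and $n=\lfloor m/(b+1)\rfloor\approx m$, and let
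$$\mathcal I=\{j-(b+1)k:\ 0\le k<n\}.$$
The blocks $\{i-b,\dots,i\}$, $i\in\mathcal I$, are disjoint subsets of $(j-m,j]$. For $J\subset\mathcal I$ set
$$w_J=\zeta_j*\Big(1_{W_j}\prod_{i\in J}(-1)^{e_i(t(\cdot))}\Big).$$
We claim that
$$\int_{V_j^*}w_J^2\lesssim m(\eta_j+\kappa_j)+m^{-N}|V_j^*|\qquad\text{if }1\le\#J\le2N.\tag{2.8}$$

Let $J^*$ be the union of the blocks belonging to $J$; its size is bounded in terms of $N$. Let $P(z)=\prod_{k=1}^b(1+z^{B^k})$. Since $\tau_{i-k}=\tau_i^{B^k}$, summing (2.7) over $e$, without and with signs, gives
$$w_\emptyset\equiv\prod_{i\in J}\big[(1+\tau_i)P(\tau_i)\big]g_0,\qquad w_J\equiv\prod_{i\in J}\big[(1-\tau_i)P(\tau_i)\big]g_0.\tag{2.9}$$
Because $B$ is odd, $(1+z)^b$ divides $P(z)$. This is the only use of the parity of $B$.

Let $\|\cdot\|$ denote the sum of the absolute values of the coefficients of a polynomial. Put
$$K=\lceil m^{1/(4N)}\rceil,\qquad D(z)=\frac1K\sum_{k=0}^{K-1}(-z)^k.$$
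Then $\|(1+z)D\|=2/K$, so
$$\|D^bP\|\lesssim K^{-b}\le m^{-N/2}.$$
Since $D(-1)=1$, we can write $1-D^b=(1+z)\chi$ with a polynomial $\chi$. Its coefficients are alternating partial sums of those of $1-D^b$, so $\|\chi\|\le2bK$. The operator
$$\Theta=\prod_{i\in J}(1-\tau_i)\chi(\tau_i)$$
therefore has norm $O(K^{2N})=O(m^{1/2})$ on $L^2$ and on $L^\infty$. Moreover
$$\Theta\prod_{i\in J}(1+\tau_i)P(\tau_i)=\prod_{i\in J}(1-\tau_i)(P-D^bP)(\tau_i),$$
and the right side differs from $\prod_{i\in J}(1-\tau_i)P(\tau_i)$ by an operator of norm $O(m^{-N/2})$ on $L^\infty$.

Apply $\Theta$ to the first relation in (2.9) and compare with the second. As $m^{1/2}B^{-m}\lesssim m^{-N/2}$, we obtain
$$w_J=\Theta w_\emptyset+F_1+F_2,\qquad\|F_1\|_\infty\lesssim m^{-N/2},\qquad\|F_2\|_2^2\lesssim m\eta_j.$$
Since $J\neq\emptyset$, the operator $\Theta$ contains a factor $1-\tau_i$. So (2.6) gives $\|\Theta w_\emptyset\|_2^2\lesssim m\kappa_j$, and (2.8) follows.

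**Step 5. Conclusion.** For $\epsilon\in\{\pm1\}^{\mathcal I}$, let $W_j^\epsilon$ be the set of $s\in W_j$ with $(-1)^{e_i(t(s))}=\epsilon_i$ for all $i\in\mathcal I$. Put $\pi_\epsilon=\zeta_j*1_{W_j^\epsilon}$. Each word of length $j$ determines $\epsilon$, and $\pi_\epsilon\gtrsim\delta_j^{-1}|W_j^\epsilon\cap L|$ on each interval $L$. Hence
$$\mathcal C_j(V_j\cap W_j)\le\delta_j^{-1}\sum_{L\subset V_j^*}\sum_\epsilon|W_j^\epsilon\cap L|^2\lesssim\int_{V_j^*}\sum_\epsilon\pi_\epsilon^2.$$
Adding nonnegative off-diagonal terms and expanding the power gives
$$\sum_\epsilon\pi_\epsilon^2\le\sum_{\epsilon,\epsilon'}\pi_\epsilon\pi_{\epsilon'}\Big(\frac{\epsilon\cdot\epsilon'}n\Big)^{2N}=n^{-2N}\sum_{\mathbf i\in\mathcal I^{2N}}w_{J(\mathbf i)}^2,$$
where $J(\mathbf i)$ is the set of indices that occur an odd number of times in $\mathbf i$. Only $O(n^N)$ tuples have $J(\mathbf i)=\emptyset$, and $0\le w_\emptyset\le1$. Using (2.8) for the other tuples,
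$$\mathcal C_j(V_j\cap W_j)\lesssim m(\eta_j+\kappa_j)+m^{-N}|V_j^*|.$$
Sum in $j$ and apply (2.1), (2.2), (2.4) and (2.5). ∎

## 3. A restricted estimate for all scales at once

Choose a real radial $\Phi\in C_c^\infty(\mathbb R^d)$, supported in $|x|\le1/(4B)$, with $\widehat\Phi(\xi)=1+O(|\xi|^d)$. Put $\Phi_j=\delta_j^{-d}\Phi(\cdot/\delta_j)$, $\psi_0=\tilde\psi_0=\Phi$, and for $j\ge1$
$$\psi_j=\Phi_j-\Phi_{j-1},\qquad\tilde\psi_j=\Phi_j+\Phi_{j-1}.$$
Then $\sum_{j\le J}\psi_j*\tilde\psi_j=\Phi_J*\Phi_J$. For $1\le t\le2$, the kernels $K_{j,t}=\psi_j*\sigma_t$ satisfy
$$|K_{j,t}(x)|\lesssim\delta_j^{-1}1_{\{||x|-t|\le\delta_j/4\}}.\tag{3.1}$$
The standard bound $|\widehat{\sigma_1}|+|\nabla\widehat{\sigma_1}|\lesssim(1+|\xi|)^{-(d-1)/2}$ gives, for $k,k'\in\{0,1\}$,
$$\big|(\delta_j|\xi|)^k(\delta_j\partial_t)^{k'}\widehat K_{j,t}(\xi)\big|^2\lesssim\delta_j^{d-1}(1+\delta_j^2|\xi|^2)^{-d}.\tag{3.2}$$

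Fix a Borel function $t:\mathbb R^d\to E$. No constant below depends on it. Define the normalized adjoint operators
$$u_j(y)=2^{-j}\int K_{j,t(x)}(x-y)g(x)\,dx.$$
The $\delta_j$-neighborhood of $E$ has measure $O(2^j\delta_j)$, so $\|u_j\|_\infty\lesssim\|g\|_\infty$. Let $\nu$ be the measure on $\mathbb N_0\times\mathbb R^d$ that is given on $\{j\}\times\mathbb R^d$ by
$$2^j\delta_j^{1-d}\,dy=\delta_j^{-(d-1)p}\,dy.$$

**Proposition 4.** *If $q>2$, $|g|\le1_U$ and $\alpha>0$, then*
$$\nu\{(j,y):|u_j(y)|>\alpha\}\lesssim_q\alpha^{-q}|U|.$$

**Proof.** We may assume $\alpha\lesssim1$. The value $u_j(y)$ depends only on $g$ within distance $3$ of $y$. So it suffices to consider $y$ in one cube $Q_0$ of diameter $1/4$, with $U$ in the $3$-neighborhood of $Q_0$. In particular $|U|\lesssim1$. We may also restrict to finitely many $j$.

Let $Y_j$ be a maximal $\delta_j$-separated subset of $\{y\in Q_0:|u_j(y)|>\alpha\}$. It suffices to prove, for each $N$, that
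$$\sum_j2^j\delta_j\#Y_j\lesssim_N\alpha^{-2-6/N}|U|.\tag{3.3}$$
For $y\in Y_j$ put
$$X_{j,y}=\{x\in U:\ ||x-y|-t(x)|\le\delta_j/4\}.$$

**Step 1. One scale.** Let $Y\subset Y_j$ and $z\in Q_0$. For $\omega\in S^{d-1}$ let
$$V_\omega=\Big\{s\ge0:\ z+s\omega\in\bigcup_{y\in Y}X_{j,y}\Big\}\subset[\tfrac12,\tfrac52].$$
Form $\mathcal C_j(V_\omega)$ with the function $s\mapsto t(z+s\omega)$. We claim that
$$\alpha^2\,2^j\delta_j\#Y\lesssim\int_{S^{d-1}}\mathcal C_j(V_\omega)\,d\omega\lesssim|U|.\tag{3.4}$$
The second inequality follows from $\mathcal C_j(V_\omega)\le|V_\omega|$.

For the first, choose unimodular $c_y$ with $c_yu_j(y)=|u_j(y)|$, and put
$$F(x,t)=\delta_j\sum_{y\in Y}c_yK_{j,t}(x-y).$$
The Fourier transform of $(1+|\xi|^2)^{-d}$ is bounded and rapidly decreasing, and $Y$ is $\delta_j$-separated. Hence
$$\int\Big|\sum_{y\in Y}c_ye^{-\mathrm iy\cdot\xi}\Big|^2(1+\delta_j^2|\xi|^2)^{-d}\,d\xi\lesssim\delta_j^{-d}\#Y.$$
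By (3.2), for $k,k'\in\{0,1\}$,
$$\|(\delta_j\nabla_x)^k(\delta_j\partial_t)^{k'}F(\cdot,t)\|_2^2\lesssim\delta_j\#Y.$$

For $L\subset[0,\infty)$ and $|v|=j$, let $F_{\omega,L,v}$ be the supremum of $|F(z+s\omega,t)|$ over $L\times I_v$. The one-dimensional Sobolev inequality in each variable gives
$$F_{\omega,L,v}^2\lesssim\delta_j^{-2}\sum_{k,k'\le1}\iint_{L\times I_v}\big|(\delta_j\partial_s)^k(\delta_j\partial_t)^{k'}F(z+s\omega,t)\big|^2ds\,dt.$$
Since $F$ is supported where $1/2\le|x-z|\le5/2$, polar coordinates yield
$$\int\delta_j\sum_{L,v}F_{\omega,L,v}^2\,d\omega\lesssim2^j\delta_j\#Y.$$
On the other hand,
$$\alpha2^j\delta_j\#Y\le\int F(x,t(x))g(x)\,dx\lesssim\int\sum_{L,v}F_{\omega,L,v}\,\big|\{s\in V_\omega\cap L:t(z+s\omega)\in I_v\}\big|\,d\omega.$$
Cauchy–Schwarz now proves (3.4).

**Step 2. Centers in one small cube.** Let $m>2N^2$ be an integer to be chosen, and put $j_0=(2d+2)Bm$. Partition $Q_0$ into congruent cubes $R$ of diameter $\rho\in[B^{-m}/4,B^{-m}/2]$. Set
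$$S_R=\sum_{j\ge j_0}2^j\delta_j\#(Y_j\cap R),\qquad U_R=\bigcup_{j\ge j_0}\ \bigcup_{y\in Y_j\cap R}X_{j,y}.$$

Fix $z\in R$ and $\omega\in S^{d-1}$. For $y\in R$, let $\rho_y\le\rho$ be the distance from $y$ to the line $z+\mathbb R\omega$, and define
$$\phi_y(t)=(y-z)\cdot\omega+\sqrt{t^2-\rho_y^2}.$$
For $t\ge1/2$ we have $0\le\phi_y'(t)-1\le4\rho^2\le B^{-2m}$. If $x=z+s\omega\in X_{j,y}$ with $s\geq 0$, then $s=\phi_y(|x-y|)$, and so $|s-\phi_y(t(x))|\le\delta_j$.

Thus Lemma 3 applies on this ray, with the pairs $(j,y)$, $j\ge j_0$, $y\in Y_j\cap R$, as indices. Integrate its conclusion in $\omega$ and use (3.4) with $Y=Y_j\cap R$. This gives
$$\alpha^2S_R\le C_N\big(m^3|U_R|+m^{-N}S_R\big),$$
with $C_N$ independent of $m$. Choose $m\approx_N\alpha^{-2/N}$ so that $C_Nm^{-N}\le\alpha^2/2$. Then
$$S':=\sum_RS_R\lesssim\alpha^{-2}m^3\sum_R|U_R|.\tag{3.5}$$
Bounding each $|U_R|$ by $|U|$ gives the preliminary estimate
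$$S'\lesssim m^{N+3}B^{dm}|U|.\tag{3.6}$$

**Step 3. Centers in different cubes.** Suppose $j\le j'$ and $|y-y'|\ge\rho$. We show that
$$|X_{j,y}\cap X_{j',y'}|\lesssim2^{j'}\delta_{j'}\cdot\delta_j/\rho.\tag{3.7}$$
Write a point of the intersection as $x=y'+r\omega$, and put $w=y'-y$, so that $\rho\le|w|\le1/4$. The radius $r\ge3/4$ lies in a set of measure $O(2^{j'}\delta_{j'})$. Also $\big||r\omega+w|-r\big|\le\delta_j$, whence $\big|2r\,\omega\cdot w+|w|^2\big|\lesssim\delta_j$. Thus $\omega\cdot w/|w|$ lies within $O(\delta_j/\rho)$ of the number $-|w|/(2r)\in[-1/4,0]$. The set of such $\omega$ has measure $O(\delta_j/\rho)$, which proves (3.7).

Only $O(1)$ cubes lie within distance $\rho$ of a given $R$. Using (3.7) and $\sum_{j\ge j_0}\delta_j\#Y_j\le2^{-j_0}S'$, we get
$$\sum_R|U_R|\lesssim|U|+\sum_{\operatorname{dist}(R,R')\ge\rho}|U_R\cap U_{R'}|\lesssim|U|+\rho^{-1}2^{-j_0}(S')^2.$$
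Now $2^{-j_0}\le B^{-(2d+2)m}$. By (3.6), the last term is $O(m^{2N+6}B^{-m}|U|^2)=O(|U|)$. So (3.5) gives $S'\lesssim\alpha^{-2}m^3|U|$.

By (3.4), the scales $j<j_0$ contribute $O(m\alpha^{-2}|U|)$. This proves (3.3). ∎

## 4. Proof of Theorem 1

### Interpolation

The map $g\mapsto(u_j)_j$ is linear, and the measure $\nu$ does not depend on $q$. By Proposition 4 and the restricted weak type form of the Marcinkiewicz theorem,
$$\Big(\sum_j\delta_j^{-(d-1)p}\|u_j\|_q^q\Big)^{1/q}\lesssim\|g\|_q\qquad(2<q<\infty).\tag{4.1}$$

Fix $\vartheta\in[1,B]$; all constants are uniform in $\vartheta$. Let $\mathcal D_l$ be the grid of cubes $\vartheta\delta_l(k+[0,1)^d)$, $k\in\mathbb Z^d$. Let $\mathbb E_l$ denote averaging over these cubes, and write $\ell(Q)$ for side length.

Let $0\le l\le j$ and $Q\in\mathcal D_l$. By (3.1), $\int_Q|K_{j,t(x)}(x-y)|\,dy\lesssim\delta_l^{d-1}$. This integral vanishes unless the distance from $x$ to the center of $Q$ is within $O(\delta_l)$ of $E$. Such $x$ form a set of measure $O(2^l\delta_l)$. Therefore
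$$\big\|\mathbb E_l|u_j|\big\|_\infty\lesssim2^{l-j}\|g\|_\infty.$$

Since $p<2$, we can fix $q_0\in(2,p')$. For $i\ge0$, consider the sublinear map $g\mapsto(\mathbb E_{j-i}|u_j|)_{j\ge i}$. It is bounded from $L^{q_0}$ to $L^{q_0}(\nu)$ by (4.1), and it has norm $O(2^{-i})$ on $L^\infty$. So for $q_0<q<\infty$,
$$\Big(\sum_{j\ge i}\delta_j^{-(d-1)p}\big\|\mathbb E_{j-i}|u_j|\big\|_q^q\Big)^{1/q}\lesssim2^{-i(1-q_0/q)}\|g\|_q.\tag{4.2}$$

### Sums of atoms

A *step function* is a finite linear combination of indicators of cubes.

**Proposition 5.** *There is $\varepsilon>0$ such that the following holds for $|r-p|\le\varepsilon$. For each $Q$ in a finite subset of $\bigcup_{l\ge0}\mathcal D_l$, let $b_Q$ be a step function with $|b_Q|\le\lambda_Q1_Q$ and $\int b_Q=0$. Then*
$$\Big\|M_E\Big(\sum_Qb_Q\Big)\Big\|_r^r\lesssim\sum_Q\ell(Q)^{-(d-1)(p-r)}\lambda_Q^r|Q|.$$

**Proof.** Put $q=r'$ and $\gamma=(d-1)(p-r)/r$, and take $\varepsilon$ so small that $q_0<q<\infty$. Let
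$$b_l=\sum_{Q\in\mathcal D_l}b_Q,\qquad b=\sum_lb_l,\qquad G_l=\sum_{Q\in\mathcal D_l}\lambda_Q1_Q,\qquad\Gamma^r=\sum_l\delta_l^{-\gamma r}\|G_l\|_r^r.$$
We must show $\|M_Eb\|_r\lesssim\Gamma$.

The function $b$ is locally constant off finitely many hyperplanes, and these meet every sphere in a null set. Hence $A_tb(x)$ is continuous in $(x,t)$ and is the bounded pointwise limit of $A_t(\Phi_J*\Phi_J*b)(x)$. After linearizing the supremum, it suffices to bound
$$\int A_{t(x)}b(x)\,g(x)\,dx=\sum_{j,l\ge0}2^j\int(\tilde\psi_j*b_l)\,u_j$$
by $C\Gamma\|g\|_q$, for bounded compactly supported $g$. We group the terms according to $i=j-l$ and use the identity
$$2^j=B^{i\gamma}\cdot\delta_l^{-\gamma}\cdot\delta_j^{-(d-1)p/q}.$$

If $i\ge0$, then $|\tilde\psi_j*b_l|\lesssim G_l^*$, where $G_l^*$ is, on each cube of $\mathcal D_l$, the maximum of $G_l$ over that cube and its neighbors. Hence
$$\Big|\int(\tilde\psi_j*b_l)u_j\Big|\lesssim\|G_l\|_r\,\big\|\mathbb E_l|u_j|\big\|_q.$$
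By Hölder's inequality and (4.2), these terms contribute $O\big(B^{i\gamma}2^{-i(1-q_0/q)}\Gamma\|g\|_q\big)$.

If $i<0$, the cancellation of the $b_Q$ gives
$$|\tilde\psi_j*b_l(x)|\lesssim B^i\delta_j^{-d}\int_{|x-y|\le C\delta_j}G_l(y)\,dy.$$
So $\|\tilde\psi_j*b_l\|_r\lesssim B^i\|G_l\|_r$. By (4.1), these terms contribute $O\big(B^{i(1+\gamma)}\Gamma\|g\|_q\big)$.

As $r\to p$ we have $\gamma\to0$ and $1-q_0/q\to1-q_0/p'>0$. Both bounds are therefore summable in $i$ when $\varepsilon$ is small. ∎

### Decomposition of $f$

By uniform approximation, we may assume that $f$ is a finite combination of indicators of standard $B$-adic cubes. Let $\mathcal M$ be the $B$-adic maximal operator and put $\Lambda=B^d$.

For $n\in\mathbb Z$, let $\mathcal Q_n$ be the finite family of maximal $B$-adic cubes on which the average of $|f|$ exceeds $\Lambda^n$. These averages are at most $\Lambda^{n+1}$, so no cube belongs to two of the families. Let $f_n$ be obtained from $f$ by replacing it with its average on each $Q\in\mathcal Q_n$. Then $|f_n|\le\Lambda^{n+1}$, and $f_n=f$ for large $n$.

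For $Q\in\mathcal Q_n$ put $b_Q=(f_{n+1}-f_n)1_Q$ and $\lambda_Q=2\Lambda^{n+2}$. Then $\int b_Q=0$ and $|b_Q|\le\lambda_Q1_Q$. For every $n_0$,
$$f=f_{n_0}+\sum_{n\ge n_0}\sum_{Q\in\mathcal Q_n}b_Q.$$
The cubes of $\mathcal Q_n$ partition $\{\mathcal Mf>\Lambda^n\}$. Therefore
$$\sum_Q\lambda_Q1_Q\lesssim\mathcal Mf,\qquad\sum_Q\lambda_Q^p|Q|\lesssim\|\mathcal Mf\|_p^p\lesssim\|f\|_p^p.\tag{4.3}$$

### The local estimate

The cubes with $\ell(Q)\le1$ are handled by Proposition 5 with $r=p$, together with (4.3). The sum of the remaining $b_Q$ is dominated by $H=\sum_{\ell(Q)>1}\lambda_Q1_Q$. This function is constant on unit cubes, so $\|M_EH\|_p\lesssim\|H\|_p\lesssim\|f\|_p$. Hence
$$\big\|(M_Ef-\Lambda^{n_0+1})_+\big\|_p\lesssim\|f\|_p.$$
Letting $n_0\to-\infty$ proves part 1.

### The global estimate

Take $n_0=0$. Let $\Omega$ be the union of the closed triples of the cubes in $\mathcal Q_0$, so that $|\Omega|\lesssim\|f\|_p^p$.

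Fix $k\in\mathbb Z$. If $\ell(Q)\ge B2^k$, then $M_{2^kE}b_Q$ vanishes off $\Omega$. After dilation by $2^{-k}$, the other cubes belong to $\bigcup_{l\ge0}\mathcal D_l$ for some $\vartheta\in[1,B]$. For any family $\mathcal F$ of these cubes, Proposition 5 gives
$$\Big\|M_{2^kE}\Big(\sum_{Q\in\mathcal F}b_Q\Big)\Big\|_r^r\lesssim\sum_{Q\in\mathcal F}\varrho_{Q,k}^{\,p-r}\lambda_Q^p|Q|,\qquad\varrho_{Q,k}=\frac{(2^k/\ell(Q))^{d-1}}{\lambda_Q}.$$
Use $r=p-\varepsilon$ for the cubes with $\varrho_{Q,k}\le1$, and $r=p+\varepsilon$ for the rest. Chebyshev's inequality and summation in $k$ give
$$|\{M_{\mathcal E}f>\Lambda+2\}|\lesssim|\Omega|+\sum_Q\lambda_Q^p|Q|\sum_{k\in\mathbb Z}\min(\varrho_{Q,k},\varrho_{Q,k}^{-1})^\varepsilon\lesssim\|f\|_p^p.$$
Part 2 follows by homogeneity. ∎

## 5. Proof of Theorem 2

### The set of radii

Let $d=2$ and $4/3<p\le2$. For $k\ge1$ define
$$i_k=\Big\lceil\frac k{2-p}\Big\rceil\quad(p<2),\qquad i_k=2^k\quad(p=2).$$
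This sequence is strictly increasing, and $i_1\ge2$. The number $k(j)=\#\{k:i_k\le j\}$ equals $\lfloor(2-p)j\rfloor$ if $p<2$, and $\lfloor\log_2j\rfloor$ if $p=2$.

Split the binary digits between the two sets
$$C=\Big\{\sum_{i\ge1,\ i\notin\{i_1,i_2,\dots\}}e_i2^{-i}\Big\},\qquad Z=\Big\{\sum_{k\ge1}e_k2^{-i_k}\Big\},$$
where all digits range over $\{0,1\}$. Put $c=1/\max C\in[1,2]$ and $E=1+cC$. Then
$$\mathcal N(E,2^{-j})\approx2^{j-k(j)},\qquad\mathcal N(Z,2^{-j})\le2^{k(j)}.$$
So $E$ has the stated covering numbers. For $p=3/2$ we have $i_k=2k$ and $E=E_4$.

### A large set of centers

Fix a large integer $n$. For $s\in[0,1)$ with binary digits $s_i$, put
$$y(s)=\sum_{k\le2n}s_{i_k}2^{-i_k}\in Z,\qquad r(s)=1+c\,(s-y(s)).$$
Then $r(s)\geq 1$ and $\operatorname{dist}(r(s),E)\le2\cdot2^{-i_{2n}}$. Let
$$\Sigma=\Big\{s\in[0,1):\ \operatorname{dist}(s,2^{-i_k}\mathbb Z)\ge\frac{2^{-i_k}}{8n}\ \text{ for all }k\le2n\Big\}.$$
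Each condition removes measure $1/(4n)$, so $|\Sigma|\ge1/2$.

Suppose $s,s'\in\Sigma$ and $y(s)\ne y(s')$. Let $k$ be the first index with $s_{i_k}\ne s'_{i_k}$. Then $|y(s)-y(s')|\le2\cdot2^{-i_k}$. A point of $2^{-i_k}\mathbb Z$ lies between $s$ and $s'$, so $|s-s'|\ge2^{-i_k}/(4n)$. Thus $y$ is $8n$-Lipschitz on $\Sigma$, and $r$ is $9cn$-Lipschitz there.

Put $\theta=(18n)^{-1/2}$. For $|x_2|\le\theta$ and $s\in\Sigma$ define
$$x_1(s)=cy(s)+\sqrt{r(s)^2-x_2^2}=1+cs+\Big(\sqrt{r(s)^2-x_2^2}-r(s)\Big).$$
The function $r\mapsto\sqrt{r^2-x_2^2}-r$ is $\theta^2$-Lipschitz on $[1,\infty)$. Hence
$$|x_1(s)-x_1(s')|\ge c(1-9n\theta^2)|s-s'|\ge\tfrac12|s-s'|.$$
By Fubini's theorem, the compact set $X=\{(x_1(s),x_2):s\in\Sigma,\ |x_2|\le\theta\}$ satisfies
$$|X|\ge\theta/2.$$

Each $x\in X$ is at distance exactly $r(s)$ from $(cy(s),0)$. So there is $t(x)\in E$ such that the circle with center $x$ and radius $t(x)$ passes within $2\cdot2^{-i_{2n}}$ of $cZ\times\{0\}$. It does so at a point where its normal makes an angle $O(\theta)$ with the first axis.

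### The test function

Let $i_n\le j<i_{2n}$. For large $n$ we have $2^{-j}\le\theta^2$. Consider the arc of length $2^{-j}/\theta$ centered at the point just described. Along it, the first coordinate varies by
$$O\big(\theta\cdot2^{-j}/\theta+(2^{-j}/\theta)^2\big)=O(2^{-j}).$$
For an absolute constant $C_0$, the arc therefore lies in
$$P_j=\{z\in\mathbb R^2:\ \operatorname{dist}(z_1,cZ)\le C_02^{-j},\ |z_2|\le C_02^{-j}/\theta\},$$
and $|P_j|\lesssim2^{k(j)}4^{-j}/\theta$.

Choose $\chi_j\in C_c(\mathbb R^2)$ with $1_{P_j}\le\chi_j\le1$ and $|\operatorname{supp}\chi_j|\le2|P_j|$. Put $a_j=(i_{k+1}-i_k)^{-1}$ for $i_k\le j<i_{k+1}$, and define
$$f=\sum_{i_n\le j<i_{2n}}a_j\,\theta\,2^j\chi_j.$$
The same radius $t(x)$ works for every $j$. Hence
$$M_Ef(x)\ge A_{t(x)}f(x)\gtrsim\sum_ja_j=n\qquad(x\in X).$$

We have $a_j\approx1$ if $p<2$, and $a_j=2^{-k(j)}\approx1/j$ if $p=2$. In both cases $\sum_{i\le j}a_i2^i\lesssim a_j2^j$. So at each point, $f$ is bounded by a constant times the largest height $a_j\theta2^j$ for which $\chi_j$ is nonzero there. Consequently
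$$\|f\|_p^p\lesssim\sum_j(a_j\theta2^j)^p|P_j|\lesssim\theta^{p-1}\sum_ja_j^p\,2^{k(j)-(2-p)j}\lesssim n\,\theta^{p-1},$$
because each block $i_k\le j<i_{k+1}$ contributes $O(1)$ to the last sum.

A weak type $(p,p)$ bound would give $n^p\theta\lesssim n\theta^{p-1}$, that is,
$$n^{(3p-4)/2}\lesssim1.$$
Since $p>4/3$, this fails as $n\to\infty$. ∎
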